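# Control of the Stefan problem for a binary mixture

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper deals with the one-phase Stefan problem with surface tension for a binary mixture in $\mathbb R^d$, $d\geqslant2$. The only control is a localized heat source, and nothing acts on the solute. We prove that a smooth state can be steered exactly to a smooth trajectory, in any positive time, if and only if the two liquid regions are isotopic and hold the same mass of solute. There is no smallness assumption and no restriction on the shapes. The interface serves as an actuator for the solute: contracting the liquid and letting it grow self-similarly produces, approximately, any concentration profile. A Runge-type argument shows that the heat source can make the interface follow such a motion. Near the target, analytic smoothing yields an observability inequality up to a finite-dimensional space, which we then remove by Brouwer's theorem.

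**Contents.** 1. Introduction and main results. 2. Discussion. 3. The linearized system. 4. Proof of Theorem 1.3. 5. Proof of Theorem 1.2. 6. Control near the target. 7. Proof of Theorem 1.1. 8. Epilogue. Appendix A. Toolkit.

**AMS Subject Classification.** 93B05, 35R35, 80A22, 93C20.

## 1. Introduction and main results

The Stefan problem describes a liquid and a solid separated by an interface which moves as the material melts or freezes. Many liquids that one wishes to freeze in a controlled way are mixtures, such as molten alloys and salt solutions. The advancing solid then expels the solute, which piles up ahead of the interface and lowers the freezing point. This feedback causes segregation and the Mullins–Sekerka instability [22, 8]. In practice one can act on the heat, but rarely on the solute.

For a pure substance, Geshkovski and Maity [14] proved that a localized heat source brings small perturbations of a flat interface to rest in a two-dimensional strip. We ask whether heat alone can prescribe the shape, the temperature and the composition of a mixture, far from equilibrium.

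### 1.1. Setup

Let $d\geqslant2$. A *domain* is a bounded, connected, open subset of $\mathbb R^d$ with smooth boundary. A *motion* is a family of domains $\Omega(t)=\Phi_t(\Omega_*)$, where the diffeomorphisms $\Phi_t$ of $\mathbb R^d$ are smooth in $(t,x)$. Two domains are *isotopic* if a motion joins them. We write
$$\Gamma(t)=\partial\Omega(t),\qquad Q=\bigcup_t\,\{t\}\times\Omega(t),\qquad \Sigma=\bigcup_t\,\{t\}\times\Gamma(t).$$
We denote by $\nu$ the outward unit normal, by $V$ the normal velocity, and by $H=\operatorname{div}_\Gamma\nu$ the mean curvature.

The liquid fills $\Omega(t)$. Its temperature $\theta$ and solute concentration $c$ obey
$$
\boxed{\begin{cases}
\partial_t\theta-\Delta\theta=u1_\omega&\text{in }Q,\\
\partial_tc-D\Delta c=0&\text{in }Q,\\
\theta+mc-\sigma H=0&\text{on }\Sigma,\\
V+\partial_\nu\theta=0&\text{on }\Sigma,\\
D\partial_\nu c+cV=0&\text{on }\Sigma.
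\end{cases}}\tag{1.1}
$$
The state is $(\Omega,\theta,c)$ and the control is $u$. The constants are the surface tension $\sigma>0$, the diffusivity $D>0$ and the liquidus slope $m\geqslant0$. The last equation says that the solid accepts no solute, as is nearly the case for brine enclosed in ice.

For a prescribed motion, the *solute problem*
$$\partial_tc-D\Delta c=0\ \text{ in }Q,\qquad D\partial_\nu c+cV=0\ \text{ on }\Sigma\tag{1.2}$$
is linear and preserves positivity. For smooth $\psi$ its solutions satisfy
$$\frac{\mathrm d}{\mathrm dt}\int_{\Omega(t)}c\,\psi=\int_{\Omega(t)}\big(c\,\partial_t\psi-D\nabla c\cdot\nabla\psi\big).\tag{1.3}$$
In particular, the mass $\int c$ is conserved.

A *trajectory* is a smooth solution of (1.1) with $u=0$ and $c>0$ up to the boundary. A smooth state $(\Omega_0,\theta_0,c_0)$, with $c_0>0$ on $\overline\Omega_0$, is *admissible* if it satisfies the compatibility conditions of all orders. This means that it is the initial value of a smooth triple which solves (1.1), with $u=0$, to infinite order at $t=0$. A solution is *of class $C^k$* if $\Phi$, $\theta$ and $c$ are $C^k$ up to the boundary.

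### 1.2. Main results

No control can change the isotopy class of the liquid or the mass of solute. Our main result says that there is no other obstruction.

**Theorem 1.1.** *Let $T>0$ and $k\geqslant2$. Let $(\Omega_0,\theta_0,c_0)$ be an admissible state and $(\hat\Omega,\hat\theta,\hat c)$ a trajectory on $[0,T]$. Let $\omega$ be a connected open set which meets $\Omega_0$ and $\hat\Omega(T)$. The following are equivalent.*

1. *The domains $\Omega_0$ and $\hat\Omega(T)$ are isotopic, and $\int_{\Omega_0}c_0=\int_{\hat\Omega(T)}\hat c(T)$.*
2. *There are a control $u\in C^k$ and a $C^k$ solution of (1.1) on $[0,T]$, with $u$ compactly supported in $\{0<t<T,\ x\in\omega\cap\Omega(t)\}$, such that*
$$(\Omega,\theta,c)(0)=(\Omega_0,\theta_0,c_0),\qquad(\Omega,\theta,c)(T)=(\hat\Omega,\hat\theta,\hat c)(T).$$

For instance, any admissible state isotopic to a ball can be brought to rest in arbitrarily short time, as a ball of prescribed radius with exactly uniform temperature and composition.

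Two intermediate results have their own interest. Both involve families indexed by a parameter $a$ in a closed Euclidean ball $\mathcal A$. The first says that the motion of the interface controls the solute.

**Theorem 1.2.** *Let $\Omega^-$ and $\Omega^+$ be motions defined near $t=0$ and $t=T_1>0$ respectively. Suppose that $\Omega^-(0)$ and $O:=\Omega^+(T_1)$ are isotopic and meet the connected open set $\omega$. Let $c_0>0$ be smooth on $\overline{\Omega^-(0)}$, and let $g^a>0$ be a smooth family of functions on $\overline O$ with the same mass as $c_0$.*

*For every $\varepsilon>0$ there is a smooth family of motions $\Omega^a$ on $[0,T_1]$, equal to $\Omega^-$ near $0$ and to $\Omega^+$ near $T_1$, and meeting $\omega$ at all times, for which the solutions of (1.2) with $c^a(0)=c_0$ satisfy*
$$\Big|\int_O\big(c^a(T_1)-g^a\big)\psi\Big|\leqslant\varepsilon\|\psi\|_{C^1(\overline O)}\qquad\text{for all }\psi\in C^1(\overline O),\ a\in\mathcal A.$$

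The second says that the heat source controls the motion of the interface. We call a function *flat* on a set if it vanishes there with all its derivatives.

**Theorem 1.3.** *Let $(\Omega^a,\theta^a,c^a)$ be a smooth family on $[0,T_2]$ which solves the last four equations of (1.1), with $c^a>0$ and with $\Omega^a(t)$ meeting $\omega$ at all times. Suppose that $R^a:=(\partial_t-\Delta)\theta^a$ is flat on $\Sigma^a$, at $t=0$ and at $t=T_2$.*

*For every $n\geqslant2$ and $\varepsilon>0$ there are smooth controls $u^a$, functions $e^a\in C_c^\infty(Q^a)$, and $C^n$ solutions $(\tilde\Omega^a,\tilde\theta^a+e^a,\tilde c^a)$ of (1.1), all continuous in $a$, with the following properties.*

1. *The triple $(\tilde\Omega^a,\tilde\theta^a,\tilde c^a)$ is $\varepsilon$-close to $(\Omega^a,\theta^a,c^a)$ in $C^n$, and equal to it at $t=0$.*
2. *The control $u^a$ is compactly supported in $\{0<t<T_2,\ x\in\omega\cap\tilde\Omega^a(t)\}$.*

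### 1.3. Strategy of proof

***Part 1. Heat moves the interface.*** Any motion meeting the hypotheses of Theorem 1.3 is produced by a heat source $R$ spread over the liquid. Up to a small error, $R$ differs from a source in $\omega$ by $(\partial_t-\Delta)e$, with $e$ compactly supported. The function $e$ may be enormous, but the interface does not see it.

***Part 2. The interface moves the solute.*** For every domain $G$, the heat kernel solves (1.2) in $\Omega(t)=\sqrt t\,G$. If this motion starts at a very small scale, every solution becomes close to a multiple of the kernel. We choose $G$ so that the restricted kernel approximates the desired profile, and then melt the surrounding solid quickly.

***Part 3. Observability up to a compact term.*** Trajectories have analytic interfaces, and adjoint states are analytic with a spatial radius independent of time. Smallness therefore propagates from $\omega$ to the interface. There it controls the adjoint concentration only through a transport equation, whose initial value remains as a compact term.

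***Part 4. Brouwer's theorem yields Theorem 1.1.*** Part 3 gives local exact controllability, provided that finitely many fictitious solute sources are added. To leading order, their amplitudes are moments of the concentration. Parts 1 and 2 let us vary these moments continuously, so the amplitudes vanish for some value of the parameter.

### 1.4. Outline

**Section 2** discusses related work and the scope of the result. **Section 3** contains the linear theory. Theorems 1.3 and 1.2 are proved in **Sections 4** and **5**. **Section 6** treats the local problem, and **Section 7** completes the proof of Theorem 1.1. Open problems are collected in **Section 8**.

### 1.5. Notation

We write $f\lesssim g$ for $f\leqslant Cg$. The letter $\chi$, with or without indices, stands for smooth cut-off functions. If $U$ is a linear functional and $J$ a time interval, $\|U\|_J$ is the norm of $U$ on test functions supported in $J$.

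## 2. Discussion

### 2.1. Previous work

The closest result is the local null-controllability theorem of Geshkovski and Maity [14]. It concerns a pure substance near a flat equilibrium in two dimensions, and rests on a Fourier decomposition. In one dimension, local controllability to trajectories is proved in [5], and a two-phase problem is treated in [4]. The temperature alone is controlled in [9], for a regularized Stefan law, and in [18], under radial symmetry. We know of no earlier exact controllability result for a Stefan problem with a solute.

Several of our tools come from elsewhere.

- Following a large controlled excursion by a local result is the pattern of Coron's return method [6]. A fixed point argument recovers directions missed by the linear test in [7].
- Glass and Horsin [15] used Runge approximation to prescribe the motion of curves in a fluid. Runge's theorem for the heat equation is due to Jones [17].
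- Deformations of the domain act as controls in [23] and, for the Schrödinger equation, in [10].
- The parameter trick of Section 6 goes back to Angenent [2] and was applied to the Stefan problem in [12].
- Observability is derived from quantitative analyticity in [3, 11]. Weights vanishing at the final time come from [13, 21].

### 2.2. The interface has to travel

The controls of Theorem 1.1 let the interface cross $\omega$ and sweep almost all of the liquid. In small time this cannot be avoided.

Suppose that a fixed ball $B'$ must remain liquid. By the maximum principle, $c(T)\geqslant e^{TD\Delta_{B'}}c_0$ in $B'$, where $\Delta_{B'}$ is the Dirichlet Laplacian. The right-hand side tends to $c_0$ as $T\to0$. Hence an equilibrium whose concentration is below $c_0$ somewhere in $B'$ cannot be reached before a positive time.

### 2.3. Extensions and limitations

**Remark 1** (Pure substances). For $m=0$ the equations for $(\Omega,\theta)$ decouple and are those of [14], posed in a bounded liquid region. Theorem 1.1 applies to them, since compatible positive concentrations are obtained by solving (1.2) from an earlier time. The rigid bottom of [14] is not covered, because we contract the whole liquid.

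**Remark 2** (Size of the controls). We impose no sign or size constraint on $u$ or $\theta$, and we obtain no bound on the cost.

## 3. The linearized system

Fix a smooth reference triple $(\Omega,\theta,c)$ on a compact time interval, with $c>0$, which solves the last four equations of (1.1). Set $R=(\partial_t-\Delta)\theta$, extended smoothly outside $Q$.

### 3.1. Change of variables

We parametrize $\Sigma$ by the normal flow $x=P(t,x')$, where $x'$ ranges over a fixed slice $\Gamma_*$ and $\partial_tP=V\nu$. On $\Sigma$, the derivative $\partial_t$ is taken at fixed $x'$. Near $\Sigma$ we use the collar coordinates $x=P(t,x')-r\nu$.

For a small function $h$ on $\Sigma$, consider the Hanzawa transform
$$\Psi_h(t,x)=x+\chi(r)\,h(t,x')\,\nu(t,x'),$$
where $\chi=1$ near $r=0$ and $\chi$ is supported in the collar. To $Y=(y,z,h)$ we associate the triple defined by $\tilde\Omega(t)=\Psi_h(t,\Omega(t))$ and
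$$\tilde\theta\circ\Psi_h=\theta+(\Psi_h-x)\cdot\nabla\theta+y,\qquad\tilde c\circ\Psi_h=c+(\Psi_h-x)\cdot\nabla c+z.\tag{3.1}$$
Every nearby triple has this form, and closeness in $C^n$ refers to $\|Y\|_{C^n}$.

Let $\mathcal N(Y)$ denote the five left-hand sides of (1.1) for this triple, composed with $\Psi_h$. The first variations of $V$, $\nu$ and $H$ are $\partial_th$, $-\nabla_\Gamma h$ and $-\Delta_\Gamma h-|\mathrm{II}|^2h$. Hence the map $Y\mapsto\mathcal N(Y)-(R\circ\Psi_h,0,0,0,0)$ vanishes at $0$, with derivative
$$
LY=\begin{pmatrix}\partial_ty-\Delta y\\ \partial_tz-D\Delta z\\ y+mz+\sigma\Delta_\Gamma h+b_1h\\ \partial_\nu y+B_2h\\ D\partial_\nu z+Vz+B_3h\end{pmatrix}.\tag{3.2}
$$
Here $b_1=\partial_\nu\theta+m\partial_\nu c+\sigma|\mathrm{II}|^2$, and
$$B_2=\partial_t-\nabla_\Gamma\theta\cdot\nabla_\Gamma+\partial_\nu^2\theta,\qquad B_3=c\,\partial_t-D\nabla_\Gamma c\cdot\nabla_\Gamma+D\partial^2_\nu c+V\partial_\nu c.$$
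We extend the motion and the coefficients to all $t\in\mathbb R$, keeping $c>0$, so that they are independent of $t$ for large $|t|$.

### 3.2. Functional setting

Let $\gamma\geqslant1$. For even $\alpha\geqslant0$, the parabolic Sobolev space $H^\alpha(Q)$ has the norm
$$\|v\|_\alpha^2=\sum_{2j+|\beta|\leqslant\alpha}\gamma^{\alpha-2j-|\beta|}\big\|e^{-\gamma t}\partial_t^j\partial_x^\beta v\big\|^2_{L^2(Q)}.$$
Other indices are defined by interpolation, and $H^\alpha(\Sigma)$ is defined likewise.

Let $\Delta_*$ be the Laplacian of $\Gamma_*$, let $\mu$ be the spectral variable of $-\Delta_*$, and let $\tau$ be dual to $t$. On $\Sigma$ we use the equivalent norm $\|\Lambda^\alpha(e^{-\gamma t}g)\|_{L^2}$, where $\Lambda=(\gamma+|\tau|+\mu)^{1/2}$. We also set $\|g\|_{\alpha,j}=\|(1-\Delta_*)^{j/2}g\|_\alpha$.

The following facts are classical [1, 19]. All bounds are uniform for large $\gamma$.

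- **(F1)** The trace maps $H^{\alpha+1/2}(Q)$ to $H^\alpha(\Sigma)$ for $\alpha>0$.
- **(F2)** Multiplication by a smooth function $\varphi$ has norm $\lesssim\|\varphi\|_\infty+\gamma^{-1/2}\|\varphi\|_{C^n}$ on $H^\alpha$, for some $n=n(\alpha)$.
- **(F3)** For $\alpha\geqslant2$ and a smooth coefficient $b$ independent of $t$ for large $|t|$, the map $v\mapsto(\partial_tv-D\Delta v,\ D\partial_\nu v+bv)$ is an isomorphism from $H^{\alpha+1/2}(Q)$ onto $H^{\alpha-3/2}(Q)\times H^{\alpha-1}(\Sigma)$.

For an even integer $s\geqslant d+6$, set
$$\mathbb E_\gamma=H^{s+1/2}(Q)^2\times\big\{h:\ \|h\|_{s+1}+\|h\|_{s,2}<\infty\big\},$$
$$\mathbb F_\gamma=H^{s-3/2}(Q)^2\times H^s(\Sigma)\times H^{s-1}(\Sigma)^2.$$
Since $\Lambda\geqslant\gamma^{1/2}$, the norm $\|h\|_{s,1}$ is of lower order:
$$\|h\|_{s,1}\leqslant\gamma^{-1/4}\big(\|h\|_{s+1}+\|h\|_{s,2}\big).\tag{3.3}$$

### 3.3. Well-posedness

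**Proposition 3.1.** *There is $\gamma_0$ such that $L:\mathbb E_\gamma\to\mathbb F_\gamma$ is an isomorphism for $\gamma\geqslant\gamma_0$, with inverse bounded uniformly in $\gamma$. If $F=0$ for $t<t_*$, then $L^{-1}F=0$ for $t<t_*$.*

*Proof.* **Step 1.** *The Neumann-to-Dirichlet map.* Let $N_Dg$ be the trace of the solution in (F3) with data $(0,g)$. Let $S=(\partial_t-\Delta_*)^{1/2}$. Its symbol $(\gamma+i\tau+\mu)^{1/2}$ has real part and modulus comparable to $\Lambda$. We claim that
$$\big\|N_Dg-D^{-1/2}S^{-1}g\big\|_s\lesssim\|g\|_{s-2,1}.\tag{3.4}$$

Set $w=D^{-1/2}e^{-rS/\sqrt D}S^{-1}g$ in the collar. Then $D\partial_\nu w=g$ and $(\partial_t-D\partial_r^2)w=\Delta_*w$. So $(\partial_t-D\Delta)(\chi(r)w)$ involves only $\partial_rw$ and tangential derivatives of $w$ of order at most two.

By Plancherel's theorem, $e^{-rS/\sqrt D}$ gains half a derivative. The $H^{s-3/2}(Q)$ norm of this residual is therefore
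$$\lesssim\|(1+\mu+\Lambda)\Lambda^{-1}g\|_{s-2}\lesssim\|g\|_{s-2,1}.$$
Also $\|bw|_\Sigma\|_{s-1}\lesssim\|g\|_{s-2}$. Applying (F3) and (F1) to the difference between the true solution and $\chi w$ gives (3.4).

**Step 2.** *Reduction to the interface.* By (F3), the first two and last two equations of $LY=F$ determine $y$ and $z$ in terms of $h$. The third equation becomes $\mathcal Ph=f$, where $\|f\|_s\lesssim\|F\|$ and
$$\mathcal Ph=-\sigma\Delta_\Gamma h-b_1h+N_1B_2h+mN_DB_3h.$$
We have $\|B_ih\|_{s-2,1}\lesssim\|h\|_{s,1}$. The differences $B_2h-\partial_th$ and $B_3h-\partial_t(ch)$ are tangential of order one, and $S^{-1}\partial_t=S+S^{-1}\Delta_*$.

Put $b_0=1+mc/\sqrt D>0$ and $v=b_0h$. Then (3.4) gives
$$\mathcal Ph=(S+A+\mathcal R)v,\qquad A=-\frac{\sigma}{b_0}\Delta_\Gamma,\qquad\|\mathcal Rv\|_s\lesssim\|v\|_{s,1}.$$

**Step 3.** *Inversion.* For $\kappa\in[0,1]$ let $A_\kappa=\kappa A-(1-\kappa)\Delta_*$. Pair $(S+A_\kappa)v$ with $-\Delta_*v$. The contribution of $S$ has non-negative real part, and Gårding's inequality on $\Gamma_*$ applies to that of $A_\kappa$. This bounds $\|v\|_{0,2}$, and the equation then bounds $Sv$. Thus
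$$\|v\|_{\alpha+1}+\|v\|_{\alpha,2}\lesssim\|(S+A_\kappa)v\|_\alpha+\|v\|_{\alpha,1}\tag{3.5}$$
for $\alpha=0$.

Apply this to $S^sv=(\partial_t-\Delta_*)^{s/2}v$. By Leibniz's rule, $\|[S^s,A_\kappa]v\|_0\lesssim\|v\|_{s,1}$, so (3.5) also holds for $\alpha=s$. By (3.3), for large $\gamma$ the operators $S+A_\kappa+\kappa\mathcal R$ are bounded below uniformly in $\kappa$ and $\gamma$. For $\kappa=0$ the operator is an invertible Fourier multiplier. The method of continuity gives invertibility for $\kappa=1$.

**Step 4.** *Causality.* The operator $e^{-\gamma t}Le^{\gamma t}$ is holomorphic in $\gamma$ and invertible for $\operatorname{Re}\gamma\geqslant\gamma_0$. For smooth compactly supported $F$, the solution $Y$ is thus holomorphic in $\gamma$ and independent of $\operatorname{Im}\gamma$, hence independent of $\gamma$. If $F=0$ for $t<t_*$, then $\|e^{-\gamma(t-t_*)}Y\|_{L^2}$ grows at most polynomially in $\gamma$. This forces $Y=0$ for $t<t_*$. The general case follows by density. ∎

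For $I=[t_*,t^*]$, let $\mathbb E(I)$ and $\mathbb F(I)$ consist of the restrictions to $t<t^*$ of elements vanishing for $t<t_*$. By Proposition 3.1, $L:\mathbb E(I)\to\mathbb F(I)$ is an isomorphism.

### 3.4. The nonlinear terms

Each component of $\mathcal N(Y)$ is a function of $(t,x)$ and of finitely many derivatives of $Y$. It is smooth in the former and analytic near $0$ in the latter. The derivatives which occur are:

- in the first two components, those of parabolic order at most two;
- in the third, $y$, $z$ and the tangential derivatives of $h$ of order at most two;
- in the last two, $\partial_th$ and the spatial derivatives of $Y$ of order at most one.

In each case these derivatives lie in the corresponding factor of $\mathbb F(I)$, which is a Banach algebra. Hence $\mathcal N-\mathcal N(0)$ is analytic from a neighborhood of $0$ in $\mathbb E(I)$ to $\mathbb F(I)$.

## 4. Proof of Theorem 1.3

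**Lemma 4.1** (Runge approximation). *Let $\mathcal U\subset\mathbb R^{1+d}$ be open. Suppose that each non-empty time slice of $\mathcal U$ is connected and meets $\omega$. Then the functions*
$$u-(\partial_t-\Delta)e,\qquad u\in C_c^\infty(\mathcal U\cap(\mathbb R\times\omega)),\quad e\in C_c^\infty(\mathcal U),$$
*are dense in $C_c^\infty(\mathcal U)$ for every $C^n$ norm.*

*Proof.* A continuous functional annihilating them is a distribution $\phi$ on $\mathcal U$ which solves $(\partial_t+\Delta)\phi=0$ and vanishes over $\omega$. Such a distribution is smooth and analytic in $x$, so it vanishes on every slice. We conclude by the Hahn–Banach theorem. ∎

*Proof of Theorem 1.3.* **Step 1.** *Stability.* Let $I=[0,T_2]$, and take $s$ so large that $\mathbb E(I)\subset C^n$. By flatness, $R^a$ extends by zero to a smooth function on $\mathbb R^{1+d}$.

For $f\in C^{n'}(\mathbb R^{1+d})$ vanishing for $t\leqslant0$, system (1.1) with heat source $R^a+f$ reads
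$$\mathcal N^a(Y)=\big((R^a+f)\circ\Psi_h,0,0,0,0\big).$$
If $n'$ is large, the difference of the two sides is a $C^2$ function of $(Y,f)$ with values in $\mathbb F(I)$. It vanishes at $(0,0)$, where its derivative in $Y$ is invertible. For small $f$, the implicit function theorem gives a solution with
$$\|Y\|_{\mathbb E(I)}\leqslant C\|f\|_{C^{n'}}.\tag{4.1}$$
After pulling back to a fixed cylinder, this solution is continuous in $(a,f)$. The constants are uniform on the compact set $\mathcal A$.

**Step 2.** *Moving the source to $\omega$.* Set
$$\mathcal U^a_\delta=\big\{(t,x)\in Q^a:\ \delta<t<T_2-\delta,\ \operatorname{dist}(x,\Gamma^a(t))>\delta\big\}.$$
For small $\delta$ these sets satisfy the hypotheses of Lemma 4.1. Since $R^a$ is flat on $\partial Q^a$, it lies within $\delta^2$, in $C^{n'}$, of an element of $C_c^\infty(\mathcal U^a_\delta)$.

For each $a$, the lemma thus provides $u$ and $e$, compactly supported in $\mathcal U^a_\delta$ and with $u$ supported over $\omega$, such that
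$$\|u-(\partial_t-\Delta)e-R^a\|_{C^{n'}}<2\delta^2.$$
These conditions are open in $a$ and convex in $(u,e)$. A partition of unity on $\mathcal A$ gives a choice $(u^a,e^a)$ which is smooth in $a$.

**Step 3.** *Conclusion.* Apply Step 1 with $f=u^a-(\partial_t-\Delta)e^a-R^a$, and call the solution $(\tilde\Omega^a,\tilde\theta^a,\tilde c^a)$. By (4.1) it is $O(\delta^2)$-close to the reference. For small $\delta$, its liquid region therefore contains the closure of $\mathcal U^a_\delta$. Adding $e^a$ to $\tilde\theta^a$ leaves the interface conditions unchanged and turns the heat source into $u^a$. ∎

## 5. Proof of Theorem 1.2

Place the origin in $\omega\cap O$. Let $M$ be the mass of $c_0$, and set
$$\tau=T_1/2,\qquad w(x)=e^{-|x|^2/(4D\tau)}.$$
Test functions on $\overline O$ extend boundedly to $C^1(\mathbb R^d)$. Below, measures are compared in the dual norm of $C^1(\mathbb R^d)$, uniformly in $a$. The error of each step is made as small as we please before the next step begins.

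**Step 1.** *A union of balls.* Partition $O$ into finitely many sets $O_l$ of positive measure and small diameter. Pick $x_l\in O_l$, one of these points being the origin. For small $\kappa>0$, define radii $r_l(a)$ by
$$\int_{B(x_l,r_l(a))}w=\kappa\int_{O_l}g^a.$$
They are small and depend smoothly on $a$. The closed balls are disjoint and contained in $O$. If $K^a$ is their union, then $Mw1_{K^a}/\int_{K^a}w$ is close to $g^a1_O$.

**Step 2.** *A domain concentrated on these balls.* Since $d\geqslant2$, the set $O\setminus K^a$ is connected. We may thus solve
$$\Delta\phi=-1\ \text{ in }O\setminus K^a,\qquad\partial_\nu\phi=0\ \text{ on }\partial K^a,\qquad\partial_\nu\phi=-\frac{|O\setminus K^a|}{|\partial O|}\ \text{ on }\partial O.$$
Extend $\nabla\phi$ to a compactly supported vector field on $\mathbb R^d$, smoothly in $(x,a)$. Let $G^a_\lambda$ be the image of $O$ under its flow at time $\lambda\geqslant0$.

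The field points inward on $\partial O$, is tangent to $\partial K^a$, and has divergence $-1$ in between. Hence the domains $G_\lambda^a$ decrease with $\lambda$, contain $K^a$, and satisfy
$$|G^a_\lambda\setminus K^a|=e^{-\lambda}|O\setminus K^a|.$$
Fix $\lambda_*$ so large that, with $G^a=G^a_{\lambda_*}$, the density
$$w^a:=M\,w\,1_{G^a}\Big/\int_{G^a}w$$
is close to $g^a1_O$.

**Step 3.** *Self-similar growth.* Let $0<\delta<\tau$ and $0<\delta'<T_1/4$. Put $t'=t-(T_1-\delta'-\tau)$, and prescribe
$$\Omega^a(t)=\sqrt{t'/\tau}\;G^a\qquad\text{for }\delta\leqslant t'\leqslant\tau.$$
Write $c=(t')^{-d/2}v(\varsigma,\xi)$, with $\varsigma=\log t'$ and $\xi=x/\sqrt{t'}$. Then (1.2) becomes an autonomous problem in the fixed domain $\tau^{-1/2}G^a$:
$$\partial_\varsigma v=\operatorname{div}\big(D\nabla v+\tfrac12\xi v\big),\qquad\big(D\nabla v+\tfrac12\xi v\big)\cdot\nu=0.$$

Its generator is self-adjoint and non-positive in $L^2(e^{|\xi|^2/4D}\mathrm d\xi)$, with compact resolvent. As the domain is connected, the kernel is spanned by $e^{-|\xi|^2/4D}$. The semigroup maps $L^1$ to $L^2$ in unit time. This bound and the spectral gap are uniform on $\mathcal A$.

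The evolution lasts for a time $\log(\tau/\delta)$ and starts from a positive function of mass $M$. Consequently,
$$\|c^a(T_1-\delta')-w^a\|_{L^2(G^a)}\longrightarrow0\quad\text{as }\delta\to0,\tag{5.1}$$
uniformly in $a$, in $\delta'$ and in the earlier motion. We fix a small $\delta$.

**Step 4.** *Fast melting.* On $[T_1-\delta',T_1]$, set $\Omega^a(t)=A_t(G^a_{\lambda(t)})$. Here $\lambda(t)$ decreases from $\lambda_*$ to $0$ and is constant near both endpoints. The map $A_t$ interpolates, by a cut-off in time, between the dilation by $\sqrt{t'/\tau}$ and diffeomorphisms which carry $O$ to $\Omega^+(t)$ and equal the identity at $T_1$.

On bounded sets, both maps are $\mathrm{Id}+O(\delta')$ in $C^2$, with bounded time derivatives. The same is then true of $A_t$. Since $G^a_{\lambda(t)}$ increases with $t$, we get $V\geqslant-C$, with $C$ independent of $\delta'$. The trace inequality is uniform on these domains, so
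$$\frac{\mathrm d}{\mathrm dt}\int c^2+2D\int|\nabla c|^2=-\int_{\Gamma(t)}c^2V\leqslant D\int|\nabla c|^2+C\int c^2.$$
With (5.1), this bounds $\nabla c$ in $L^2$ over the melting phase, independently of $\delta'$. By (1.3), the integral $\int c\psi$ changes during this phase by at most $C\sqrt{\delta'}\,\|\nabla\psi\|_\infty$. Taking $\delta'$ small gives the required estimate.

**Step 5.** *The initial motion.* Follow $\Omega^-$ for a short time and slow it to rest, at a domain which contains a point $x_0\in\omega$. Let $(\Phi_\lambda)_{\lambda\in[0,1]}$, with $\Phi_0=\mathrm{Id}$, carry this domain to $O$. After appending a flow supported in $O$, we may assume $\Phi_1(x_0)=0$. After composing with translations, we may assume that $\Phi_\lambda(x_0)$ runs along a path in $\omega$.

Next shrink $O$ to $G^a$ through the domains $G^a_\lambda$. Finally, dilate $G^a$ by a smooth positive factor which joins the motion of Step 3. These last domains, like those of Steps 3 and 4, contain the origin. Reparametrizing time makes the concatenation smooth and fits it into the available interval. ∎

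## 6. Control near the target

In this section the reference triple is the trajectory $(\hat\Omega,\hat\theta,\hat c)$. Choose $0<T_1<T_2<T_3<T$ and a ball $B$ whose closure lies in $\omega\cap\hat\Omega(t)$ for all $t\in[T_1,T]$. We take the collar disjoint from $\overline B$ at these times. Let $\chi_\omega\in C_c^\infty(B)$ be equal to $1$ on a smaller ball, and fix an even $s\geqslant2k+d+6$.

### 6.1. Analyticity

**Lemma 6.1.** *For $0<t<T$, the hypersurface $\Sigma$ and the coefficients of $L$ are real analytic.*

*Proof.* Fix $t_*$ in the interior of an interval $I\subset(0,T)$. Let $\chi(t)$ vanish near the left end of $I$ and equal $1$ near $t_*$. For small $(\lambda,\xi)\in\mathbb R\times\mathbb R^d$, pull the trajectory back by
$$(t,x)\mapsto(t+\lambda\chi(t),\ x+\chi(t)\xi).$$
The new triple solves (1.1) with $u=0$, after $\partial_t$ and $V$ are replaced by
$$\frac{\partial_t-\chi'\xi\cdot\nabla}{1+\lambda\chi'}\qquad\text{and}\qquad\frac{V+\chi'\xi\cdot\nu}{1+\lambda\chi'}.$$

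Its coordinates $Y(\lambda,\xi)\in\mathbb E(I)$ are continuous in $(\lambda,\xi)$. By Section 3.4, they solve an equation which is analytic in $(Y,\lambda,\xi)$ and whose derivative in $Y$ at the origin is $L$. By the analytic implicit function theorem, $Y(\lambda,\xi)$ is analytic.

Evaluate it at $(t_*,x_*)\in\Sigma$, with $\xi$ tangent to $\Gamma(t_*)$ at $x_*$. The map
$$(\lambda,\xi)\mapsto\big(t_*+\lambda,\ x_*+\xi+h(\lambda,\xi)(t_*,x_*)\,\nu(t_*,x_*)\big)$$
represents $\Sigma$ as an analytic graph. By (3.1), $\hat\theta$ and $\hat c$ are analytic on this graph. Their first normal derivatives are analytic by the boundary conditions, and their second normal derivatives by the heat equations. ∎

We write an element of $\mathbb F_\gamma^*$ as $U=(\eta,\zeta,\ell_1,\ell_2,\ell_3)$. The first two components are distributions supported in $\overline Q$, and the others are distributions on $\Sigma$. Norms refer to $\gamma=\gamma_0$ unless stated otherwise.

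**Lemma 6.2** (Analytic smoothing). *There are $C$, $\varrho>0$ and $p\geqslant1$ with the following property. Let $t_*\in[T_2,T_3]$, let $\delta$ be small, and suppose $L^*U=0$ on $J=(t_*-5\delta,t_*+5\delta)$.*

*Then $U$ is analytic up to the boundary for $|t-t_*|\leqslant\delta$. In the variables $((t-t_*)/\delta,x)$, its components extend holomorphically to the complex $\varrho$-neighborhoods of the corresponding parts of $\overline Q$ and $\Sigma$, where they are bounded by $Ce^{\delta^{-p}}\|U\|_J$. Moreover, $(\partial_t+\Delta)\eta=(\partial_t+D\Delta)\zeta=0$, and on $\Sigma$*
$$\ell_1=V\eta-\partial_\nu\eta,\qquad\ell_2=\eta,\qquad\ell_3=\zeta,\qquad D\partial_\nu\zeta=-m\ell_1,\tag{6.1}$$
$$B_3^*\ell_3=-(\sigma\Delta_\Gamma+b_1)\ell_1-B_2^*\ell_2.\tag{6.2}$$

*Proof.* **Step 1.** *A holomorphic family of operators.* Fix a point of $\Gamma_*$, an analytic chart around it, and a cut-off $\chi_0$ in this chart which equals $1$ near the point. Let $\beta(t)$ be a cut-off at scale $\delta$, equal to $1$ for $|t-t_*|\leqslant2\delta$ and supported in $|t-t_*|<3\delta$. Define $\Xi=\Xi_{\lambda,\xi}$ by
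$$\Xi(t,x)=\Big(t+\delta\lambda\beta,\ \ x+\chi(r)\big[P(t+\delta\lambda\beta,\,x'+\beta\chi_0(x')\xi)-P(t,x')\big]\Big).$$
For small real $(\lambda,\xi)$, this is a diffeomorphism of $\overline Q$ which maps time slices to time slices. Let $L_{\lambda,\xi}$ be the pull-back of $L$ by $\Xi$.

By the chain rule and Lemma 6.1, the coefficients of $L_{\lambda,\xi}$ extend holomorphically to small complex $(\lambda,\xi)$. The principal coefficients differ from those of $L$ by $O(|\lambda|+|\xi|)$ in the supremum norm, uniformly in $\delta$. These are the coefficients of $\partial_t$ and $\nabla^2$ in the first two components, of $y$, $z$ and $\nabla_\Gamma^2h$ in the third, and of $\nabla y$, $\nabla z$ and $\partial_th$ in the last two.

Any fixed $C^n$ norm of any coefficient is $O(\delta^{-C})$. The non-principal terms gain at least $\gamma^{-1/4}$, by (3.3) and the definition of the norms. So (F2) gives
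$$\|L_{\lambda,\xi}-L\|_{\mathbb E_\gamma\to\mathbb F_\gamma}\lesssim|\lambda|+|\xi|+\delta^{-C}\gamma^{-1/4}.$$
Take $\gamma=\delta^{-p}$ with $p$ large. By Proposition 3.1, $L_{\lambda,\xi}^{-1}$ is holomorphic and uniformly bounded on a polydisc independent of $\delta$.

**Step 2.** *The boundary components.* Let $\chi_1(t)$ be supported in $J$ and equal to $1$ for $|t-t_*|\leqslant4\delta$. Then $Z:=L^*(\chi_1U)=[L^*,\chi_1]U$ is supported where $\Xi$ is the identity. For real parameters and $F$ supported in $|t-t_*|<2\delta$,
$$\langle U,F\circ\Xi^{-1}\rangle=\langle Z,L^{-1}(F\circ\Xi^{-1})\rangle=\langle Z,L_{\lambda,\xi}^{-1}F\rangle.\tag{6.3}$$
The last expression is holomorphic. It is bounded by $C\gamma^Ce^{10\gamma\delta}\|U\|_J\|F\|$, the factor in front accounting for the change of weight from $\gamma_0$ to $\gamma$.

Take for $F$ a boundary source supported where $\chi_0=1$. Then $F\circ\Xi^{-1}$ is the translate of $F$ by $(\delta\lambda,\xi)$. Cauchy's inequalities give analytic bounds for all derivatives of the $\ell_i$, in the rescaled variables and in one fixed negative Sobolev norm. Sobolev embedding makes these bounds pointwise, at the cost of a power of $\delta$. This proves the claim for the $\ell_i$.

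**Step 3.** *Near the boundary.* Lemma A.1 gives an analytic solution $\eta'$ of $(\partial_t+\Delta)\eta'=0$ in a two-sided collar of fixed width, with $\eta'=\ell_2$ and $\partial_\nu\eta'=V\ell_2-\ell_1$ on $\Sigma$.

For test functions $y$ supported in this collar, Green's formula and the identity $\langle U,L(y,0,0)\rangle=0$ give
$$\int_Q\eta'(\partial_t-\Delta)y=-\int_\Sigma(\ell_1y+\ell_2\partial_\nu y)=\langle\eta,(\partial_t-\Delta)y\rangle.$$
So $\eta-\eta'1_Q$ solves the backward heat equation across $\Sigma$ and vanishes outside $\overline Q$. By analyticity in $x$, it is zero.

The same argument applies to $\zeta$, with Cauchy data $(\ell_3,-m\ell_1/D)$. This proves (6.1) and, after increasing $p$, the bound in a collar of fixed width. Testing with $(0,0,h)$ gives (6.2).

**Step 4.** *The interior.* For a point outside this collar, modify $\Xi$ as follows. Take $\chi_0=0$, use a thinner cut-off $\chi(r)$, and add $\beta(t)\chi_2(x)\xi$, where $\xi\in\mathbb R^d$ and $\chi_2$ is an interior cut-off equal to $1$ near the point. Then $\Xi$ is a translation near that point, and (6.3) applies to interior sources. ∎

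### 6.2. Observability

Set
$$q=2p+1,\qquad\rho(t)=\exp\big(-(T_3-t)^{-q}\big).$$
Let $\mathbb E_0$, $\mathbb F_0$ and $\mathbb U_0$ consist of the elements of $\mathbb E_{\gamma_0}$, $\mathbb F_{\gamma_0}$ and $H^{s-3/2}(Q)$ supported in $T_2\leqslant t\leqslant T_3$. Smooth functions supported in $T_2<t<T_3$ are dense in these spaces.

**Proposition 6.1.** *There is a compact operator $\mathcal K$ on $(\rho^3\mathbb F_0)^*$, with values in a Hilbert space, such that every $U\in(\rho^3\mathbb F_0)^*$ satisfies*
$$\|\rho^3U\|_{\mathbb F_0^*}\lesssim\|\rho^2L^*U\|_{\mathbb E_0^*}+\|\rho^2\chi_\omega\eta\|_{\mathbb U_0^*}+\|\mathcal KU\|.\tag{6.4}$$

*Proof.* **Step 1.** *The compact term.* For $j\geqslant j_0$, with $j_0$ large, set
$$t_j=T_3-\frac1j,\qquad\delta_j=\frac3{j^2},\qquad I_j=\{|t-t_j|\leqslant\delta_j\},\qquad J_j=\{|t-t_j|<6\delta_j\}\subset(T_2,T_3).$$
Take $\chi_j\geqslant0$ supported in $(t_{j-1},t_{j+1})$, with sum $1$ on $[t_{j_0},T_3)$ and with derivatives bounded by powers of $j$. Both $\chi_j$ and $\chi_{j+1}$ are supported in $I_j$.

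Since $\hat c>0$, the operator $B_3$ is a transport operator on $\Sigma$. Choose $b>0$ with $B_3b=0$. In coordinates following the characteristics, $B_3(bh)=\hat c\,b\,\partial_th$.

Define a distribution $\varpi$ in these coordinates by $\langle\varpi,g\rangle=\langle\ell_3,\hat c\,b\,g\rangle$. Then $\varpi$ is a smooth positive multiple of $\ell_3$, and $\partial_t\varpi$ is a smooth multiple of $B_3^*\ell_3$. Set
$$\varpi_j=\int\chi_j\varpi\,\mathrm dt\Big/\int\chi_j\,\mathrm dt,\qquad\mathcal KU=\varpi_{j_0}\in H^{-s}(\Gamma_*).$$
The operator $\mathcal K$ is compact, since it is bounded into $H^{1-s}(\Gamma_*)$.

We normalize the left-hand side of (6.4) to $1$ and call the right-hand side $\varepsilon$. We may assume $\varepsilon\leqslant1$, and we must bound $\varepsilon$ from below.

**Step 2.** *Localization.* Write $X\preccurlyeq X'$ if $X\leqslant Ce^{Cj^{q-1}}X'$, with $C$ independent of $j$ and $U$. This relation absorbs powers of $j$, the factor $e^{\delta_j^{-p}}$, and the variation of $\rho$ over $J_j$. Set
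$$E_j(\kappa)=\varepsilon^\kappa e^{(3-\kappa)j^q},\qquad0\leqslant\kappa\leqslant1.$$
This quantity is non-increasing in $\kappa$, and $E_j(0)^{1-\kappa}E_j(\kappa')^\kappa=E_j(\kappa\kappa')$. By the normalization,
$$\|U\|_{J_j}\preccurlyeq E_j(0),\qquad\|L^*U\|_{J_j}+\|\chi_\omega\eta\|_{J_j}\preccurlyeq E_j(1).$$

Let $\tilde\chi_j$ be supported in $J_j$ and equal to $1$ for $|t-t_j|\leqslant5\delta_j$. Split $U=U'+U''$, with $U''=(L^*)^{-1}(\tilde\chi_jL^*U)$. Then $\|U''\|\preccurlyeq E_j(1)$, and Lemma 6.2 applies to $U'$ with a bound $\preccurlyeq E_j(0)$.

**Step 3.** *From $\omega$ to the interface.* We have $\|\chi_\omega\eta'\|_{J_j}\preccurlyeq E_j(1)$. By Lemma A.2 there is a fixed $\kappa\in(0,1)$ such that $|\eta'|\preccurlyeq E_j(\kappa)$ in a complex neighborhood of $\overline Q\cap\{t\in I_j\}$. This neighborhood has a fixed radius in the rescaled variables.

By (6.1) and (6.2), the same bound holds for $\ell_1'$, $\ell_2'$ and $\partial_\nu\zeta'$ in a smaller neighborhood, and for $\partial_t\varpi'$ over $I_j$. Taking $U''$ into account,
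$$\|\varpi_{j+1}-\varpi_j\|_{H^{-s}}+\sup_{t\in I_j}\|\varpi'(t)-\varpi_j\|_{H^{-s}}\preccurlyeq E_j(\kappa).$$
Since $\|\varpi_{j_0}\|_{H^{-s}}\leqslant\varepsilon$ and $E_j(\kappa)$ increases with $j$, summation gives
$$\sup_{t\in I_j}\|\varpi'(t)\|_{H^{-s}}\preccurlyeq E_j(\kappa).$$

**Step 4.** *From the interface to the solute.* We decrease $\kappa$ if necessary. Lemma A.2, applied in charts of $\Sigma$, gives $|\ell_3'|\preccurlyeq E_j(\kappa^2)$ in a complex neighborhood. Both Cauchy data of $\zeta'$ are now $\preccurlyeq E_j(\kappa^2)$.

By Lemma A.1, $\zeta'$ satisfies the same bound in a ball centered on $\Sigma$. A last use of Lemma A.2 gives $|\zeta'|\preccurlyeq E_j(\kappa^3)$ over $I_j$, together with any fixed number of derivatives. Hence $\|U\|_{I_j}\preccurlyeq E_j(\kappa^3)$, and
$$\sum_{j>j_0}\|\rho^3\chi_jU\|_{\mathbb F_0^*}\lesssim\varepsilon^{\kappa^3}\sum_je^{Cj^{q-1}-\kappa^3j^q}\lesssim\varepsilon^{\kappa^3}.$$

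**Step 5.** *Early times.* Let $\chi_*=1-\sum_{j>j_0}\chi_j$. Its derivative is supported in the interior of $I_{j_0}$, so $\|L^*(\chi_*U)\|_{\mathbb E_0^*}\lesssim\varepsilon^{\kappa^3}$.

For $F\in\mathbb F_0$, the function $L^{-1}F$ vanishes for $t<T_2$. Cutting it off beyond the support of $\chi_*$ gives $Y\in\mathbb E_0$ with $\|Y\|\lesssim\|F\|$ and $\langle\chi_*U,F\rangle=\langle L^*(\chi_*U),Y\rangle$. Thus $\|\chi_*U\|_{\mathbb F_0^*}\lesssim\varepsilon^{\kappa^3}$.

Together with Step 4, this gives $1\lesssim\varepsilon^{\kappa^3}$. ∎

**Proposition 6.2** (Linear controllability with fictitious sources). *There are an integer $N\geqslant0$ and smooth solutions $\zeta_0=1,\zeta_1,\dots,\zeta_N$ of*
$$(\partial_t+D\Delta)\zeta=0\ \text{ in }Q,\qquad\partial_\nu\zeta=0\ \text{ on }\Sigma,\qquad T_1\leqslant t<T_3,\tag{6.5}$$
*with the following properties.*

1. *The functions $\zeta_i(T_1)$ are linearly independent, and $B_3^*\zeta_i=0$ for $t>T_2$.*
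2. *There are $\varphi_0,\dots,\varphi_N\in C_c^\infty((T_2,T_3)\times B)$ with $\int_Q\zeta_i\varphi_j=\delta_{ij}$.*
3. *There is a bounded linear map $F\mapsto(W,f)$ from $\rho^3\mathbb F_0$ to $\rho^2\mathbb E_0\times\rho^2\mathbb U_0$ such that*
$$LW=F+\Big(\chi_\omega f,\ \sum_i\mu_i\varphi_i,\ 0,0,0\Big),\qquad\mu_i=-\langle U_i,F\rangle,$$
*where $U_i=(0,\zeta_i,0,0,\zeta_i)$.*

*Proof.* The operator $\mathcal T(W,f)=LW-(\chi_\omega f,0,0,0,0)$, with its maximal domain, is closed and densely defined from $\rho^2\mathbb E_0\times\rho^2\mathbb U_0$ to $\rho^3\mathbb F_0$. By (6.4), $\mathcal T^*$ has finite-dimensional kernel and closed range. Hence $\mathcal T$ has range $(\ker\mathcal T^*)^\perp$ and a bounded linear right inverse on that range.

Let $U\in\ker\mathcal T^*$. By Lemma 6.2 it is analytic for $T_2<t<T_3$, so $\chi_\omega\eta=0$ forces $\eta=0$. By (6.1) and (6.2), $U=(0,\zeta,0,0,\zeta)$, where $\zeta$ solves (6.5) and $B_3^*\zeta=0$. Solving (6.5) toward decreasing times extends $\zeta$ smoothly down to $T_1$. The map $\zeta\mapsto\zeta(T_1)$ is injective by backward uniqueness [20].

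The choice $\zeta=1$ gives an element of the kernel. Indeed, $\langle U_0,LW\rangle=0$ for $W\in\mathbb E_0$ follows by linearizing the mass balance
$$\int_Q(\partial_tc-D\Delta c)+\int_\Sigma(D\partial_\nu c+cV)=\Big[\int_{\Omega(t)}c\Big]_{T_2}^{T_3}.$$

Complete $U_0$ to a basis $U_0,\dots,U_N$ of the kernel. By analyticity the $\zeta_i$ are independent on $(T_2,T_3)\times B$, which provides the $\varphi_i$. Finally, $F+(0,\sum\mu_i\varphi_i,0,0,0)$ is orthogonal to the kernel, so it lies in the range of $\mathcal T$. ∎

### 6.3. Fixed point argument

**Proposition 6.3.** *Let $Y=(y,z,h)$ be small in $C^{s+2}$ over $[T_2,T_3]$, and zero for $t\geqslant(T_2+T_3)/2$. Suppose that the derivatives of $\mathcal N(Y)$ of order at most $s$ vanish at $t=T_2$. Then there are $W\in\mathbb E_0$, $f\in\mathbb U_0$ and $\mu\in\mathbb R^{N+1}$, depending continuously on $Y$, such that*
$$\mathcal N(Y+W)=\Big(\chi_\omega f,\ \sum_i\mu_i\varphi_i,\ 0,0,0\Big),\tag{6.6}$$
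$$\mu_i=-\int_{\hat\Omega(T_2)}\zeta_i\,z-\int_{\hat\Gamma(T_2)}\hat c\,\zeta_i\,h+O\big(\|Y\|_{C^{s+2}}^2\big).\tag{6.7}$$

*Proof.* Write $\mathcal N=L+\mathcal Q$. Equation (6.6) is the equation of Proposition 6.2 with
$$F=F(W):=-\mathcal N(Y)-\mathcal Q(Y+W)+\mathcal Q(Y).$$
By the vanishing hypothesis, $\|F(0)\|_{\rho^3\mathbb F_0}\lesssim\|Y\|$.

By Section 3.4, $F(W)-F(W')$ is a sum of products of three factors: a bounded coefficient, a derivative of $W-W'$, and a derivative of $Y$, $W$ or $W'$. The products containing $Y$ vanish near $T_3$, so the weights play no role in them. The others carry a factor $\rho^4(T_3-t)^{-C}$, whose quotient by $\rho^3$ is smooth. Thus
$$\|F(W)-F(W')\|_{\rho^3\mathbb F_0}\lesssim\big(\|Y\|+\|W\|_{\rho^2\mathbb E_0}+\|W'\|_{\rho^2\mathbb E_0}\big)\|W-W'\|_{\rho^2\mathbb E_0}.$$

Banach's theorem gives a solution with $\|W\|_{\rho^2\mathbb E_0}\lesssim\|Y\|$, continuous in $Y$. Moreover, up to $O(\|Y\|^2)$, the number $\mu_i=-\langle U_i,F(W)\rangle$ equals
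$$\int_{Q\cap\{t>T_2\}}\zeta_i(\partial_tz-D\Delta z)+\int_{\Sigma\cap\{t>T_2\}}\zeta_i(D\partial_\nu z+Vz+B_3h).$$
Integrating by parts, and using (6.5) and $B_3^*\zeta_i=0$, leaves only the terms at $t=T_2$. This is (6.7). ∎

## 7. Proof of Theorem 1.1

The second statement implies the first, because mass is conserved and a $C^k$ isotopy between smooth domains can be smoothed.

Assume the first statement. We keep $T_1$, $T_2$, $T_3$, $s$ and the $\zeta_i$ from Section 6. Let $\varepsilon>0$ be small and let $\mathcal A=\{a\in\mathbb R^N:|a|\leqslant\varepsilon\}$, which is a single point if $N=0$. The constants implied by $O(\cdot)$ below are independent of $\varepsilon$ and $a$.

**Step 1.** *The motion and the concentration.* Choose $\psi_1,\dots,\psi_N\in C_c^\infty(\hat\Omega(T_1))$ with $\int\zeta_i(T_1)\psi_j=\delta_{ij}$ for $0\leqslant i\leqslant N$. For small $\varepsilon$, the densities
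$$g^a=\hat c(T_1)+\sum_ja_j\psi_j$$
are positive and have the mass of $c_0$.

Apply Theorem 1.2 with accuracy $\varepsilon^2$. We take $\Omega^+=\hat\Omega$, and for $\Omega^-$ the motion given by the admissibility of the initial state. Continue by $\Omega^a=\hat\Omega$ on $[T_1,T_2]$. By the compatibility conditions, the solutions $c^a$ of (1.2) are smooth in $(t,x,a)$ up to $t=0$.

By (1.3) and (6.5), $\int\zeta_i(c^a-\hat c)$ is constant on $[T_1,T_2]$. Hence
$$\int_{\hat\Omega(T_2)}\zeta_i\,(c^a-\hat c)=a_i+O(\varepsilon^2),\qquad1\leqslant i\leqslant N.\tag{7.1}$$
Furthermore, $(c^a-\hat c)(T_1)$ is $O(\varepsilon)$ in the dual of $C^1$. Parabolic smoothing in the fixed motion $\hat\Omega$ shows that $c^a-\hat c$ is $O(\varepsilon)$ in every $C^n$ norm near $t=T_2$.

**Step 2.** *A temperature.* We construct $\theta^a$ satisfying the hypotheses of Theorem 1.3. In collar coordinates, the heat equation can be solved for $\partial_r^2\theta$. The Cauchy data
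$$\theta=\sigma H-mc^a,\qquad\partial_\nu\theta=-V$$
therefore determine a unique formal power series in $r$ which solves it. By uniqueness, at $t=0$ this series agrees to infinite order with that of the temperature given by admissibility.

Near $T_2$, its coefficients differ from those of $\hat\theta$ by fixed differential operators applied to $(c^a-\hat c)|_\Sigma$. Each difference is thus $O(\varepsilon)$. Borel's construction gives a smooth family $\theta^a(T_2)$ with this series, such that
$$\|\theta^a(T_2)-\hat\theta(T_2)\|_{C^{4s+8}}=O(\varepsilon).$$
Indeed, we use a fixed cut-off for the terms of degree at most $4s+8$. For the others we use cut-offs so narrow that their total contribution is at most $\varepsilon$.

Prescribe the time derivatives at $t=T_2$ by $\partial_t^j\theta^a=\Delta^j\theta^a$, and those at $t=0$ by $\Delta^j\theta_0$. The jets now given on the three faces of $Q^a$ agree at the corners. By Borel's theorem again, they belong to a smooth family $\theta^a$. By construction, $(\partial_t-\Delta)\theta^a$ is flat on $\partial Q^a$.

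**Step 3.** *Gluing.* Apply Theorem 1.3 with a large $n$. We obtain controlled solutions on $[0,T_2]$ which start from $(\Omega_0,\theta_0,c_0)$, depend continuously on $a$, and are uncontrolled near $T_2$.

Near $T_2$, let $Y_-^a=(y,z,h)$ be their coordinates (3.1) relative to the target. The accuracy in Theorem 1.3 is arbitrary. We may therefore assume that, at $t=T_2$, all derivatives of $Y^a_-$ up to order $2s+4$ are $O(\varepsilon)$, and that
$$h=O(\varepsilon^2),\qquad z=c^a-\hat c+O(\varepsilon^2).\tag{7.2}$$

Pull the target back to a cylinder. For $t\geqslant T_2$, let $Y^a$ be the Taylor polynomial in time of $Y_-^a$ at $T_2$, of degree $s+2$, multiplied by a fixed cut-off. Then $\|Y^a\|_{C^{s+2}}=O(\varepsilon)$, and Proposition 6.3 applies. It gives $W^a$, $f^a$ and $\mu(a)$.

By the choice of $s$, elements of $\mathbb E_0$ and $\mathbb U_0$ are $C^k$ when extended by zero. We use the controlled solution up to $T_2$, the triple $Y^a+W^a$ on $[T_2,T_3]$, and the target afterwards. This is a $C^k$ solution with the required initial and final states, and its control has the required support. Its only defect is the source $\sum_i\mu_i(a)\varphi_i$ in the equation for $c$.

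**Step 4.** *Removing the fictitious sources.* Since $\int_Q\varphi_i=\delta_{0i}$, these sources add the mass $\mu_0(a)$. The initial and final masses are equal, so $\mu_0(a)=0$.

For $i\geqslant1$, (6.7), (7.1) and (7.2) give
$$\mu_i(a)=-a_i+O(\varepsilon^2).$$
For small $\varepsilon$, the continuous map $a\mapsto a+(\mu_1(a),\dots,\mu_N(a))$ therefore sends $\mathcal A$ into itself. By Brouwer's theorem it has a fixed point. At that point all the $\mu_i$ vanish, and we have a solution of (1.1). ∎

## 8. Epilogue

One localized heat source controls the shape, temperature and composition of a binary mixture, globally and in any time. The following questions remain.

1. **The linear test.** At a spherical equilibrium, $B_3^*\zeta=0$ says that $\partial_t\zeta$ has zero Cauchy data, and it follows that $N=0$. We do not know whether $N\geqslant1$ occurs for some trajectory.

2. **Several solutes.** The motion of Section 5 separates species with different diffusivities, since the Gaussian $w$ depends on $D$. Exact controllability is less clear, because (6.2) would then observe only one combination of the adjoint concentrations.

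3. **Solute in the solid.** If the solid absorbs part of the solute, then contracting the liquid no longer erases the initial profile. The small-time reachable set may be smaller.

4. **Constraints.** It would be valuable to describe the compositions reachable under a lower bound on the temperature, or with a heater that must remain immersed. By Section 2.2, the latter constraint produces a positive minimal time.

## Appendix A. Toolkit

**Lemma A.1** (Lateral Cauchy problem). *Let $\Sigma$ be analytic near a compact time interval containing $t_*$. Use the rescaled time $\tau=(t-t_*)/\delta$, with $\delta$ small. For every small $\varrho>0$ there are $\varrho',C>0$, independent of $\delta$ and $t_*$, with the following property.*

*Suppose that $g_0,g_1$ are holomorphic and bounded by $M$ in the complex $\varrho$-neighborhood of a point of $\Sigma$ with $|\tau|\leqslant1$. Then the problem*
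$$(\partial_t+D\Delta)v=0,\qquad v=g_0,\quad\partial_\nu v=g_1\ \text{ on }\Sigma$$
*has a unique holomorphic solution in the complex $\varrho'$-neighborhood of that point, and $|v|\leqslant Ce^{C/\delta}M$.*

*Proof.* Add a variable $w$ and consider $(\partial_w\partial_\tau+D\Delta)\tilde v=0$, with Cauchy data $e^{w/\delta}g_0$ and $e^{w/\delta}g_1$. In collar coordinates, the operator is $D\partial_r^2$ plus terms of order at most two containing at most one $\partial_r$. Its coefficients are holomorphic and bounded uniformly in $\delta$.

The linear Cauchy–Kovalevskaya theorem [16, Section 9.4] gives a unique solution on a fixed polydisc, bounded by a constant times the supremum of the data. By uniqueness, $\partial_w\tilde v=\tilde v/\delta$. So $\tilde v=e^{w/\delta}v$, and $v$ is the required solution. ∎

**Lemma A.2** (Propagation of smallness). *Let $K\subset\mathbb R^l$ be compact and connected. Let $v$ be holomorphic and bounded by $M$ in the complex $\varrho$-neighborhood of $K$. Let $B'$ be a real ball of radius $\varrho'\leqslant\varrho/2$ centered in $K$. Then*
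$$|v|\leqslant CM^{1-\kappa}\|v\|_{H^{-n}(B')}^\kappa$$
*in the complex $\varrho/2$-neighborhood of $K$. The constants $C$ and $\kappa\in(0,1)$ depend only on $l$, $n$, $\varrho$, $\varrho'$ and a bound on the diameter of $K$.*

*Proof.* Interpolation with Cauchy's inequalities reduces the claim to the same estimate with the supremum norm on $\frac12B'$. That estimate is classical (see [24, 3]). It follows from the two-constants theorem, used one variable at a time along a chain of balls centered in $K$. The length of the chain is bounded in terms of the listed quantities. ∎
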